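\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[margin=1in,includehead,includefoot]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\NP}{\mathsf{NP}}
\newcommand{\CoNP}{\mathsf{coNP}}
\newcommand{\Poly}{\mathsf{P}}
\newcommand{\arr}{ARRIVAL}
\newcommand{\dbar}{\overline{d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\rem}{\mathrm{rem}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}

\title[Algorithms for \arr\ and $\ell_1$-contractions]{A near-quartic algorithm for \arr\\ and a polynomial algorithm for $\ell_1$-contractions}
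\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  \arr\ asks where a train ends up in a network of $n$ switches that
  flip whenever they are passed. Fan and Kim recently solved it with
  $O(n^5)$ operations on rational numbers of $O(n^2)$ bits. We give a
  combinatorial algorithm that needs $O(n^4\log n)$ additions,
  comparisons and shifts of $O(n)$-bit integers. It remains polynomial
  for exponentially many trains and for arbitrary rotor orders with
  multiplicities written in binary. We then show that the graph is not
  needed at all: an $\eps$-approximate fixed point of any
  $\ell_1$-nonexpansive map on $[0,1]^n$ can be found in time polynomial
  in $n$ and $\log(1/\eps)$.
\end{abstract}

\maketitle

\section{INTRODUCTION}
\label{sec:intro}

A train travels through a directed graph in which every vertex has two
outgoing edges. Each vertex sends the train along its first edge, on the
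next visit along its second edge, and so on in alternation. The \arr\
problem, due to Dohrau et al.~\cite{Dohrau}, is to predict which
destination the train reaches. On $n$ vertices the journey may take
exponentially many steps, so we cannot afford to watch it.

Dohrau et al.\ placed \arr\ in $\NP\cap\CoNP$, and for some years all
known algorithms were exponential~\cite{NextStop}. G\"artner,
Haslebacher and Hoang~\cite{GHH} achieved runtime
$2^{O(\sqrt n\log n)}$ through a reduction to Tarski fixed points. They
also pointed out that this does not yield the \emph{run profile}, which
records how often each edge is used. Ghorbani, Lopes and Mnich lowered
the exponent to $O(n^{1/3}\log^{2/3}n)$; see~\cite[Section~1.1]{FanKim}.

Very recently, Fan and Kim~\cite{FanKim} proved that \arr\ is in
$\Poly$. Their algorithm computes the run profile with $O(n^5)$ exact
rational operations, on numbers that their analysis bounds by $O(n^2)$
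bits. This amounts to $\tilde O(n^7)$ bit operations, where $\tilde O$
hides polylogarithmic factors. It is the best bound that we know of.

Two established generalizations are not covered by this result. The
first is \arr\ on \emph{rotor multigraphs}, where each vertex cycles
through an arbitrary list of successors, and where both the number of
trains and the multiplicities in the lists are written in binary. Fan
and Kim treat one train and explicit lists. Their bound is proportional
to the total length of the lists, which can be exponential in the binary
encoding. For many trains, polynomial time was known on certain path
multigraphs~\cite{Auger}, and quasi-polynomial time on tree-like
multigraphs~\cite{GHM}.

The second generalization forgets the graph.
Haslebacher~\cite{Haslebacher} reduced \arr\ to approximating the fixed
point of an $\ell_1$-\emph{contraction}, and raised the question of
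efficient algorithms for the latter problem. Polynomially many queries
to the map suffice~\cite{HLSW}, but the known runtimes are exponential
in the dimension or in the number of bits of
precision~\cite{UEOPL,CLY}. Polynomial time is known for
$\ell_2$~\cite{Sikorski}, for $\ell_p$ with even $p$~\cite{DFZ}, and, by
work of OpenAI, for $\ell_\infty$ (see the exposition by
Fearnley~\cite{Fearnley}). To our knowledge, the case of $\ell_1$ has
remained open.

In this paper, we improve the runtime for \arr\ and solve both
generalizations in deterministic polynomial time. We compute the run
profile of an \arr\ instance with $O(n^4\log n)$ additions, comparisons
and shifts of $O(n)$-bit integers, hence with $\tilde O(n^5)$ bit
operations (Theorem~\ref{thm:arrival}). The same algorithm is polynomial
on all rotor multigraphs (Theorem~\ref{thm:rotor}). A second algorithm
finds an $\eps$-approximate fixed point of any $\ell_1$-nonexpansive map
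on $[0,1]^n$ in time polynomial in $n$ and $\log(1/\eps)$
(Theorem~\ref{thm:l1}). It follows that the \emph{least} Tarski fixed
point of a monotone $\ell_1$-nonexpansive map on an integer grid can be
found in polynomial time (Theorem~\ref{thm:tarski}). We do not claim
that the exponent for \arr\ is optimal; a gap remains to the $O(n^2)$
bits needed to write down the run profile.

Both algorithms follow a principle of Fan and Kim. One solves a coarse
version of the problem, shows that its solution is in the right place in
at least one unknown coordinate, and refines all coordinates. Our
Lemmata~\ref{lem:hit} and~\ref{lem:cellhit} are counterparts of their
``missing period'' lemma. What is new are the coarse problems and the
ways of solving them. Fan and Kim \emph{average} the switches and solve
linear systems. We \emph{sort} long blocks of departures, which keeps
the problem integral, needs no periodicity, and allows simulation in
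near-linear time. We keep the number of blocks small by doubling
weights, in the manner of Littlestone~\cite{Littlestone} and
Clarkson~\cite{Clarkson}; multiplicative weights also drive the
$\ell_\infty$ algorithm~\cite{Fearnley}. For a general contraction,
there are no switches to average or to sort. There, we move a
probability distribution through a grid until it is a fixed point in
expectation. Expected fixed points are also used by Daskalakis, Farina
and Zhang~\cite{DFZ}. Ours must in addition be confined to one cell of
the grid, and finding one is the main step for $\ell_1$.

\section{\arr}
\label{sec:arrival}

We work from the start with many trains and arbitrary switching rules.

\begin{definition}[Instance]
  An \emph{instance} $A=(V,T,b,\sigma)$ consists of a set $V$ of $n\geq2$
  vertices, a nonempty set $T$ of destinations disjoint from $V$, a
  vector $b\in\N_0^V$ of initial numbers of trains, and for every
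  $v\in V$ a \emph{timetable} $\sigma_v(1),\sigma_v(2),\ldots\in V\cup T$.
  We write $B=\sum_v b_v$.
\end{definition}

A \emph{move} at $v\in V$ is possible if a train is at $v$. The $j$-th
move at $v$ takes one train from $v$ to $\sigma_v(j)$. A \emph{run} is a
maximal sequence of moves, so a finite run ends with all trains in $T$.
Let $e_w$ denote the unit vector of $w\in V\cup T$, and let
\[
  g_v(j)=e_{\sigma_v(1)}+\cdots+e_{\sigma_v(j)}
\]
record where the first $j$ departures from $v$ go. Inequalities between
vectors are componentwise. After $x_v$ moves at every vertex $v$, the
number of trains at $w\in V$ is
\[
  t(x)_w=b_w+\sum_{v\in V}g_v(x_v)_w-x_w .
\]
The following fact is well known~\cite{HLMPPW,GHH}.

\begin{lemma}\label{lem:abelian}
  If some run is finite and makes $y_v$ moves at each $v\in V$, then so
  does every run.
\end{lemma}

\begin{proof}
  We have $t(y)=0$. If $x\leq y$ and $x_w=y_w$, then
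  $t(x)_w\leq t(y)_w=0$, so no move at $w$ is possible. Hence every run
  is finite, with counts $y'\leq y$. By symmetry, $y'=y$.
\end{proof}

We call $y$ the \emph{run profile}. The vectors $g_v(y_v)$ tell us how
often each edge is used, and thus how many trains reach each
destination.

\begin{definition}[Rotor instance]
  In a \emph{rotor instance}, every timetable $\sigma_v$ is periodic.
  Its period, of length $p_v$, is given as a list of $m_v$ pairs $(w,q)$,
  each standing for $q\geq1$ consecutive copies of the \emph{successor}
  $w$. The numbers $q$ and $b_v$ are written in binary, and we put
  $m=\sum_v m_v$. The instance is \emph{terminating} if from every
  vertex, some path of successors leads to $T$.
\end{definition}

We assume that every destination is the successor of some vertex, so
$|T|\leq m$. An \emph{\arr\ instance} is a terminating rotor instance
with $B=1$, $T=\{d,\dbar\}$, and $p_v=2$ for all $v$. As usual,
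termination is no restriction, since we can merge all vertices without a
path to $T$ into an extra destination.

\begin{lemma}\label{lem:bound}
  Let $A$ be a terminating rotor instance, and let
  \[
    L=\Big\lceil\log_2\Big(n(B+1)\prod_{v\in V}p_v\Big)\Big\rceil .
  \]
  Then all runs are finite, and $y_v\leq 2^L$ for all $v\in V$.
\end{lemma}

\begin{proof}
  Consider a finite sequence of moves with counts $x$, and put $x_w=0$
  for $w\in T$. A successor $w$ of $v$ has seen at least
  $\floor{x_v/p_v}$ arrivals, and at most $x_w+B$. Hence
  $x_v\leq p_v(x_w+B+1)$. By induction along a shortest path
  $v=v_k,\ldots,v_1,v_0$ with $v_0\in T$, we get
  $x_v\leq k(B+1)p_{v_1}\cdots p_{v_k}\leq 2^L$.
\end{proof}

The number $L$ is linear in the encoding length of $A$, and we have
$L\geq\log_2 m$. For \arr\ instances, $L=O(n)$.

\section{A GENERAL FRAMEWORK}
\label{sec:framework}

Throughout this section, $A$ is an instance with finite runs and run
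profile $y$, and $N$ is a known upper bound on all $y_v$.

\subsection{The idea}
Simulation is slow because the timetables change direction so often. We
therefore cut each timetable into a few blocks and sort each block by
successor. The sorted timetables consist of a few long constant
stretches, and each stretch can be simulated at once.

The run profile of the sorted instance may be far from $y$. However,
sorting does not affect a block that is used completely or not at all.
This will imply that at some vertex, the sorted run ends in the same
block as the true run. We cannot tell at which vertex this happens, so
we will pay more attention to the final block of every vertex.

\subsection{Sorted instances}

\begin{definition}[Sorted instance]
  For every $v\in V$, let $\{1,\ldots,N\}$ be partitioned into intervals,
  the \emph{blocks} of $v$. A block is \emph{long} if it has at least two
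  elements. The \emph{sorted instance}
  $\tilde A=(V,T,b,\tilde\sigma)$ arises by permuting the entries of
  $\sigma_v$ within each block so that equal entries become consecutive,
  and by setting $\tilde\sigma_v(j)=d$ for all $j>N$, where $d\in T$ is
  fixed.
\end{definition}

A run of $\tilde A$ has at most $nN+B$ moves, so $\tilde A$ has a run
profile $x$. Define $\tilde g_v$ from $\tilde\sigma_v$ as before. We
call $c$ a \emph{checkpoint} of $v$ if $c=0$ or if $c$ is the last
element of a block of $v$. At a checkpoint, $\tilde g_v(c)=g_v(c)$. We
say that $v$ is \emph{hit} if $x_v$ and $y_v$ lie in the same long block
of $v$.

\begin{lemma}\label{lem:hit}
  If no vertex is hit, then $x=y$.
\end{lemma}

\begin{proof}
  Let $v\in V$. If $x_v<y_v$, then the two numbers are not in a common
  block, so there is a checkpoint $c$ with $x_v\leq c<y_v$. This gives
  $\tilde g_v(x_v)\leq\tilde g_v(c)=g_v(c)\leq g_v(y_v-1)$. The case
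  $x_v>y_v$ is symmetric, where we take $c=N$ if $x_v>N$. If $x_v=y_v$,
  then this number is $0$ or forms a block by itself, so it is a
  checkpoint. With $\Delta_v=g_v(y_v)-\tilde g_v(x_v)$, we thus have
  \begin{equation}\label{eq:compare}
    \Delta_v\geq e_{\sigma_v(y_v)}\ \text{ if }x_v<y_v,\qquad
    \Delta_v=0\ \text{ if }x_v=y_v,\qquad
    \Delta_v\leq-e_{\tilde\sigma_v(x_v)}\ \text{ if }x_v>y_v.
  \end{equation}

  Suppose that $S=\{v\in V:x_v<y_v\}$ is nonempty. Both runs leave no
  train in $V$, so $y_w-x_w=\sum_v(\Delta_v)_w$ for all $w\in V$. Using
  \eqref{eq:compare} twice,
  \[
    \sum_{w\in S}(y_w-x_w)
    \leq\sum_{v\in S}\sum_{w\in S}(\Delta_v)_w
    \leq\sum_{v\in S}\sum_{w\in V\cup T}(\Delta_v)_w
    =\sum_{v\in S}(y_v-x_v).
  \]
  So equality holds throughout, and $\Delta_v$ vanishes outside $S$ for
  every $v\in S$. By \eqref{eq:compare}, $\sigma_v(y_v)\in S$ for every
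  $v\in S$.

  Now take a run of $A$ and consider its last move at a vertex of $S$.
  Such a move exists, as $y_v\geq1$ on $S$. It is the $y_v$-th move at
  some $v\in S$, so it takes a train to a vertex of $S$. This train has
  to move again, a contradiction. Hence $y\leq x$. The same argument with
  the roles of $A$ and $\tilde A$ exchanged gives $x\leq y$.
\end{proof}

\subsection{The Express Procedure}
We represent each sorted timetable as a list of \emph{segments}, each
consisting of a successor and a positive number of repetitions. The
infinite tail becomes a last segment of length $B+1$ with successor $d$.
This segment is never used up, as there are only $B$ trains.

During the simulation, $s[v]$ is the successor in the current segment of
$v$, and $\rem[v]$ is the number of entries that remain in this segment.
We maintain a forest $F$ on $V\cup T$ that consists of some of the edges
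$(v,s[v])$, directed towards the roots. Trains are sent in bulk along
paths of $F$ and around the cycles that they close; see
Algorithm~\ref{alg:express}. Dean and Munshi~\cite{DeanMunshi} use
dynamic trees in a similar way for stable allocations.

\begin{algorithm}[htb]
\DontPrintSemicolon
\KwIn{sorted instance $\tilde A$, given by its segments}
\KwOut{run profile of $\tilde A$}
$t\gets b$, with no trains in $T$; let $F$ have no edges\;
initialize $s[v]$ and $\rem[v]$ from the first segment of each $v\in V$\;
\While{there is $v\in V$ with $t[v]>0$}{
  pick such a vertex $v$, and let $r$ be the root of its tree\;
  \uIf{$r\neq v$}{
    let $P$ be the vertices on the tree path from $v$ to $r$, without $r$\;
    $\tau\gets\min(t[v],\min_{u\in P}\rem[u])$ \tcc*[r]{$\tau$ trains go to $r$}
    $t[v]\gets t[v]-\tau$; $t[r]\gets t[r]+\tau$; subtract $\tau$ from $\rem[u]$ for all $u\in P$\;
  }
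  \uElseIf{$s[v]$ is not in the tree of $v$}{
    add the edge $(v,s[v])$ to $F$\;
  }
  \Else{
    let $P$ be the vertices on the tree path from $s[v]$ to $v$, with both ends\;
    $\tau\gets\min_{u\in P}\rem[u]$ \tcc*[r]{one train makes $\tau$ laps}
    subtract $\tau$ from $\rem[u]$ for all $u\in P$\;
  }
  \For{$u$ with $\rem[u]=0$}{
    remove $(u,s[u])$ from $F$ if present, and advance $u$ to its next segment\;
  }
}
\Return{the number of timetable entries used at each vertex}
\caption{Express Procedure}
\label{alg:express}
\end{algorithm}

\begin{lemma}\label{lem:express}
  If $\tilde A$ has $M$ segments in total, then
  Algorithm~\ref{alg:express} (Express Procedure) computes its run
  profile with $O(M\log(n+|T|))$ additions, subtractions, comparisons and
  pointer operations. All counts involved have $O(\log(N+B+1))$ bits.
\end{lemma}

\begin{proof}
  Every iteration performs a possibly empty sequence of moves of
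  $\tilde A$, and we stop only when all trains are in $T$. By
  Lemma~\ref{lem:abelian}, the output is correct.

  An edge leaves $F$ only when its segment is used up. Hence at most $M$
  iterations add an edge, and at most $M$ iterations use up a segment.
  Every other iteration moves all trains from a non-root to a root, and so
  decreases the number of non-roots that hold a train. This number is
  initially zero, and it grows only when an edge is added, by one. So
  there are at most $3M$ iterations.

  We store $F$ in the dynamic trees of Sleator and
  Tarjan~\cite{SleatorTarjan}, with cost $\rem[u]$ on the edge
  $(u,s[u])$. On $\nu$ vertices, this data structure supports each of the
  following with $O(\log\nu)$ operations of the stated kinds: finding the
  root of a vertex; reading the cost of an edge; finding a cheapest edge
  on the path to the root; adding a number to all costs on this path;
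  linking a root to another tree; and cutting an edge. We need $O(1)$ of
  these per iteration, and $O(1)$ more per segment that is used up. The
  vertices holding trains are kept in a list.
\end{proof}

\section{NEAR-QUARTIC ALGORITHM FOR \arr}
\label{sec:quartic}

Lemmata~\ref{lem:hit} and~\ref{lem:express} already give a polynomial
algorithm. In each round, we could halve the block containing $x_v$ at
every vertex. Unless $x=y$, this halves a block containing some $y_v$,
which can happen only $O(n\log N)$ times. But the blocks accumulate. To
be faster, we recompute them in every round from weights, so that each
vertex has only $O(n)$ of them.

Let $N=2^L$, and let $K$ be the power of two with $4n\leq K<8n$. For
every vertex $v$, we maintain positive integer weights
$\omega_v(1),\ldots,\omega_v(N)$ with sum $W_v$. Let $q_0=0$, and for
$i=1,\ldots,K$ let $q_i$ be the least $j$ such that
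$\omega_v(1)+\cdots+\omega_v(j)\geq iW_v/K$. In particular, $q_K=N$. The
\emph{balanced blocks} of $v$ are the singletons
$\{q_1\},\ldots,\{q_K\}$, without repetitions, and the nonempty sets
$\{q_{i-1}+1,\ldots,q_i-1\}$. There are at most $2K$ of them, and each
long one has weight less than $W_v/K$.

\begin{algorithm}[htb]
\DontPrintSemicolon
\KwIn{instance $A$ whose run profile is bounded by $N=2^L$}
\KwOut{run profile of $A$}
$\omega_v(j)\gets1$ for all $v\in V$ and $j\in\{1,\ldots,N\}$\;
\While{true}{
  form the sorted instance $\tilde A$ for the balanced blocks\;
  compute its run profile $x$ with Algorithm~\ref{alg:express} (Express Procedure)\;
  \lIf{no $x_v$ lies in a long block of $v$}{\Return{$x$}}
  \For{$v\in V$ such that $x_v$ lies in a long block $I$ of $v$}{
    double $\omega_v(j)$ for all $j\in I$\;
  }
}
\caption{Refinement Procedure}
\label{alg:refine}
\end{algorithm}

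\begin{lemma}\label{lem:rounds}
  Algorithm~\ref{alg:refine} (Refinement Procedure) returns $y$ after at
  most $2nL+1$ rounds. Throughout, $W_v\leq N^2$ for all $v$.
\end{lemma}

\begin{proof}
  When the procedure returns, no vertex is hit, so $x=y$ by
  Lemma~\ref{lem:hit}. In every other round, some vertex is hit. If
  $x\neq y$, this is Lemma~\ref{lem:hit}. If $x=y$, it holds because some
  $x_v$ lies in a long block. At a vertex $v$ that is hit, the weight
  $\omega_v(y_v)$ is doubled. On the other hand, each $W_v$ grows by a
  factor of at most $1+1/K$ per round. After $R$ rounds that do not
  return, we therefore have
  \[
    2^R\leq\prod_{v:\,y_v\geq1}\omega_v(y_v)\leq\prod_{v\in V}W_v
    \leq N^n\Big(1+\frac1K\Big)^{nR}\leq 2^{nL}e^{R/4}\leq2^{nL+R/2}.
  \]
  Hence $R\leq2nL$, and $W_v\leq Ne^{R/K}\leq Ne^{L/2}\leq N^2$.
\end{proof}

\begin{theorem}\label{thm:rotor}
  Let $A$ be a terminating rotor instance, with $L$ as in
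  Lemma~\ref{lem:bound}. The run profile of $A$ can be computed with
  $O(n^2mL\log(mL))$ arithmetic operations on integers of $O(L)$ bits. In
  particular, it can be computed in time polynomial in the binary
  encoding length of $A$.
\end{theorem}

\begin{proof}
  By Lemmata~\ref{lem:bound} and~\ref{lem:rounds}, it suffices to
  implement one round with $O(nm\log(mL))$ operations.

  The endpoints of the intervals doubled so far cut $\{1,\ldots,N\}$ into
  $O(nL)$ pieces, and on each piece $\omega_v$ is a constant power of two.
  We store the pieces in the leaves of a balanced search tree. Each node
  holds the total weight below it, and the number of doublings not yet
  passed on to its children. Doubling an interval then takes
  $O(\log(nL))$ additions, comparisons and shifts. So does finding a
  number $q_i$: we descend to the piece containing it, and locate it
  within the piece by a shift. The balanced blocks of all vertices thus
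  cost $O(nK\log(nL))$ operations.

  For a checkpoint $c$ of $v$, we obtain $g_v(c)$ with $O(m_v)$
  operations, by dividing $c$ by $p_v$ and scanning the period. The
  difference of these vectors at consecutive checkpoints gives the at
  most $m_v$ segments of a block. So $\tilde A$ has $M\leq2Km+n=O(nm)$
  segments, and we construct it with $O(nm)$ operations. By
  Lemma~\ref{lem:express}, we solve it with $O(nm\log m)$ operations. All
  numbers have $O(L)$ bits by Lemma~\ref{lem:rounds}.
\end{proof}

\begin{theorem}\label{thm:arrival}
  An \arr\ instance with $n$ vertices can be decided, and its run profile
  computed, with $O(n^4\log n)$ additions, subtractions, comparisons and
  shifts of $O(n)$-bit integers (and as many pointer operations). This
  takes $\tilde O(n^5)$ bit operations.
\end{theorem}

\begin{proof}
  We apply Theorem~\ref{thm:rotor} with $m\leq2n$ and $L=O(n)$. General
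  multiplications and divisions were only needed to evaluate $g_v$. Here,
  $g_v(c)=\ceil{c/2}\,e_{\sigma_v(1)}+\floor{c/2}\,e_{\sigma_v(2)}$.
\end{proof}

We remark that periodicity only served to obtain $N$ and to evaluate
$g_v$. The algorithm is polynomial in $n$, $|T|$, $\log N$ and
$\log(B+1)$ for arbitrary timetables, given an oracle for the
functions $g_v$.

\section{\texorpdfstring{$\ell_1$}{l1}-CONTRACTIONS}
\label{sec:l1}

In this section, $\norm{\cdot}$ is the $\ell_1$-norm, and $n\geq2$ is the
dimension. A map $f:[0,1]^n\to[0,1]^n$ is a
\emph{$(1-\gamma)$-contraction} if
$\norm{f(x)-f(x')}\leq(1-\gamma)\norm{x-x'}$ for all $x,x'$, where
$0<\gamma<1$. It is \emph{nonexpansive} if this holds with $\gamma=0$. We
do not assume that $f$ is monotone. An oracle returns $f(x)$ as a
rational vector for each rational query $x$. As usual, polynomial time
includes a polynomial dependence on the length of the longest answer.

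\subsection{Local distributions}
The role of the blocks is now played by a \emph{grid}
$G=G_1\times\cdots\times G_n$, where each $G_i$ is a finite set of
rationals with $\{0,1\}\subseteq G_i\subset[0,1]$. Its \emph{size} is
$M=\sum_i|G_i|$. A \emph{cell} is a box $\prod_i[a_i,a_i']$ in which
$a_i<a_i'$ are consecutive elements of $G_i$.

\begin{definition}[Local distribution]
  A probability distribution $\mu$ is \emph{local} if it is supported on
  the corners of one cell. Its \emph{residual} is
  $r(\mu)=\E_{x\sim\mu}[f(x)-x]$.
\end{definition}

A local distribution with a small residual takes the place of the sorted
run. The next lemma says that its mean is close to the fixed point,
unless some long side of its cell contains the corresponding coordinate
of the fixed point.

\begin{lemma}\label{lem:cellhit}
  Let $f$ be a $(1-\gamma)$-contraction with fixed point $y$. Let $\mu$ be
  a distribution on the corners of the cell $C=\prod_i[a_i,a_i']$, with
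  mean $\bar x$, and let $\lambda\geq0$. If $a_i'-a_i\leq\lambda$ for
  every $i$ with $a_i<y_i<a_i'$, then
  \[
    \gamma\norm{\bar x-y}\leq\norm{r(\mu)}+n\lambda .
  \]
\end{lemma}

\begin{proof}
  Let $s_i=1$ if $y_i\leq a_i$, let $s_i=-1$ if $y_i\geq a_i'$, and let
  $s_i=0$ otherwise. For all $x\in C$,
  \[
    \langle s,x-y\rangle\geq\norm{x-y}-n\lambda
    \quad\text{and}\quad
    \langle s,f(x)-y\rangle\leq\norm{f(x)-f(y)}\leq(1-\gamma)\norm{x-y}.
  \]
  Hence $\gamma\norm{x-y}\leq\langle s,x-f(x)\rangle+n\lambda$. As $s$ does
  not depend on $x$, the claim follows by taking expectations and using
  the convexity of the norm.
\end{proof}

\subsection{The Drift Procedure}
We now show how to find a local distribution with residual at most
$\eta$ in norm, for a nonexpansive $f$ and a given $\eta\in(0,1)$.

Think of a positive $r(\mu)_i$ as an amount of trains waiting at $i$, and
of a negative one as an amount of anti-trains. Pushing $\mu$ up in
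coordinate $i$ dispatches trains from $i$, and pushing it down dispatches
anti-trains. They may reappear elsewhere, with either sign, but their
total amount does not grow. We always leave a small deposit behind. If a
coordinate ever wants to reverse its direction, then two deposits of
opposite sign cancel, and the residual shrinks. Until then, all
coordinates move monotonically, which cannot go on for long in a small
grid.

\subsubsection*{Ledgers}
A \emph{direction} is an element $k\in\Dir=\{\pm1,\ldots,\pm n\}$, and we
put $e_{-i}=-e_i$ for the unit vectors $e_1,\ldots,e_n$. A \emph{ledger}
for $\mu$ is a vector $h\in\R_{\geq0}^{\Dir}$ with
$\sum_k h_ke_k=r(\mu)$, that is, with $h_i-h_{-i}=r(\mu)_i$ for all $i$.
Its \emph{total} is $|h|=\sum_k h_k$. For $a\in\R^n$, define
$a^{\pm}\in\R_{\geq0}^{\Dir}$ by $a^{\pm}_k=\max(0,\langle a,e_k\rangle)$.
Then $r(\mu)^{\pm}$ is a ledger for $\mu$ with total $\norm{r(\mu)}$.

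Given a threshold $\theta>0$, we call $k$ \emph{active} if
$h_k\geq\theta$, and we write $\Act$ for the set of active directions.
Suppose that $\mu$ is local and that no two opposite directions are
active. In particular, $|\Act|\leq n$.

\subsubsection*{Pushing}
Let $k=\pm i$ be active. Its \emph{rear value} $z_k$ is the smallest
value of $x_i$ in the support of $\mu$ if $k=i$, and the largest one if
$k=-i$. Its \emph{rear mass} is the probability that $x_i=z_k$. Its
\emph{front value} $z_k'$ is the element of $G_i$ that follows $z_k$ in
direction $k$.

The front value exists. Otherwise, say for $k=i$, we have $x_i=1$ on the
whole support. Then $r(\mu)_i\leq0$, so $h_{-i}\geq h_i\geq\theta$, and
$-k$ is active as well. The case $k=-i$ is symmetric. Since $\mu$ is
local, $x_i\in\{z_k,z_k'\}$ on its support.

Let $\mu_k$ be the distribution obtained from $\mu$ by setting $x_i$ to
$z_k'$ in every point. Put $a^k=r(\mu_k)-r(\mu)$, and define
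$c^k\in\R^{\Dir}$ by
\[
  c^k_k=\langle a^k,e_k\rangle,\qquad c^k_{-k}=0,\qquad
  c^k_l=\max(0,\langle a^k,e_l\rangle)\quad\text{for }l\neq\pm k .
\]

\begin{lemma}\label{lem:column}
  We have $\sum_l c^k_le_l=a^k$ and $\sum_l c^k_l\leq0$. Moreover,
  $c^k_l\geq0$ for all $l\neq k$.
\end{lemma}

\begin{proof}
  Only the second statement needs an argument. Let $x$ be in the support
  of $\mu$, and let $x'=x+\delta e_k$ be its image, where $\delta\geq0$.
  Put $a=(f(x')-x')-(f(x)-x)$. Then
  \[
    \delta\geq\norm{f(x')-f(x)}=\norm{a+\delta e_k}
    \geq\delta+\langle a,e_k\rangle+\sum_{j\neq i}|a_j| .
  \]
  So $\langle a,e_k\rangle+\sum_{j\neq i}|a_j|\leq0$. The left-hand side is
  convex in $a$, so the inequality also holds for the expectation $a^k$ of
  $a$. For $a^k$, the left-hand side is $\sum_l c^k_l$.
\end{proof}

A \emph{push} finds an optimal solution $(\alpha_k)_{k\in\Act}$ of the
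linear program
\begin{equation}\label{eq:lp}
  \text{maximize }\sum_{k\in\Act}\alpha_k
  \quad\text{subject to}\quad
  0\leq\alpha_l\leq\frac1n,\quad
  h_l+\sum_{k\in\Act}\alpha_kc^k_l\geq\theta\qquad(l\in\Act),
\end{equation}
which is bounded and has the feasible solution $0$. It then replaces
$\mu$ and $h$ by
\[
  \mu'=\Big(1-\sum_{k\in\Act}\alpha_k\Big)\mu+\sum_{k\in\Act}\alpha_k\mu_k,
  \qquad
  h'=h+\sum_{k\in\Act}\alpha_kc^k .
\]

\begin{lemma}\label{lem:push}
  The distribution $\mu'$ is local, and $h'$ is a ledger for $\mu'$ with
  $|h'|\leq|h|$. For every $k=\pm i\in\Act$, the following hold.
  \begin{itemize}
  \item[(i)] On the support of $\mu'$ we have $x_i\in\{z_k,z_k'\}$, and
    $\mu'(x_i=z_k)=(1-\alpha_k)\,\mu(x_i=z_k)$.
  \item[(ii)] We have $h'_k\geq\theta$, with equality unless
    $\alpha_k=1/n$.
  \end{itemize}
\end{lemma}

\begin{proof}
  As $|\Act|\leq n$, $\mu'$ is a probability distribution. Since $-k$ is
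  not active, all $\mu_l$ with $l\neq k$ have the same $i$-th marginal as
  $\mu$. This gives (i). Coordinates without an active direction keep
  their marginals, so $\mu'$ is local.

  We have $h'_l\geq\theta$ for active $l$ by \eqref{eq:lp}, and
  $h'_l\geq h_l$ for all other $l$ by Lemma~\ref{lem:column}. The residual
  is linear in the distribution, so the same lemma shows that $h'$ is a
  ledger for $\mu'$ and that $|h'|\leq|h|$. Finally, if $\alpha_k<1/n$ and
  $h'_k>\theta$, then we can increase $\alpha_k$ a little. No other
  constraint is violated, because $c^k_l\geq0$ for $l\neq k$. This
  contradicts optimality.
\end{proof}

\subsubsection*{Rounding}
Repeated pushes would blow up both the support and the lengths of the
numbers. Let $Q$ be the least power of two with $Q\geq(48n^4M/\eta)^2$. We
call a local distribution \emph{short} if it has at most $2n+2$ points in
its support and all its probabilities are multiples of $1/Q$.

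\begin{lemma}\label{lem:round}
  From $\mu'$ and $h'$, we can compute in polynomial time a short local
  distribution $\mu''$ and a ledger $h''$ for it, such that the following
  hold.
  \begin{itemize}
  \item[(i)] For every $k=\pm i\in\Act$, we have $x_i\in\{z_k,z_k'\}$ on the
    support of $\mu''$, and $\mu''(x_i=z_k)\leq\mu'(x_i=z_k)$.
  \item[(ii)] We have $h''\geq h'$ and $|h''|\leq|h'|+8n^2/Q$, and
    $h''_{-1},\ldots,h''_{-n}$ are multiples of $1/Q$.
  \end{itemize}
\end{lemma}

\begin{proof}
  By Carath\'eodory's theorem, there is a distribution on at most $2n+1$
  points of the support of $\mu'$ under which $(x,f(x))\in\R^{2n}$ has the
  same mean. It is a basic solution of a linear system with nonnegative
  variables, and can be found in polynomial time~\cite{GLS}. It has the
  same residual as $\mu'$. It also has the same marginals, since each
  coordinate takes at most two values.

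  We round its probabilities down to multiples of $1/Q$. The lost mass, at
  most $3n/Q$, goes to one further point. In a coordinate with an active
  direction $k$, this point has the value $z_k'$. In the other
  coordinates, it agrees with some point of the support. The resulting
  $\mu''$ is short and satisfies (i).

  Since $\norm{f(x)-x}\leq n$ everywhere, $a=r(\mu'')-r(\mu')$ has norm at
  most $6n^2/Q$. The vector $h'+a^{\pm}$ is a ledger for $\mu''$. For each
  $i$, we add the same amount from $[0,1/Q)$ to its entries $i$ and $-i$,
  so that the latter becomes a multiple of $1/Q$. This yields $h''$ and
  proves (ii).
\end{proof}

\begin{algorithm}[htb]
\DontPrintSemicolon
\KwIn{nonexpansive $f$, grid $G$, short local distribution $\mu$ with $\rho=\norm{r(\mu)}>\eta$}
\KwOut{short local distribution with residual at most $(1-\frac1{2n})\rho$ in norm}
$\theta\gets\rho/(2n)$; $h\gets r(\mu)^{\pm}$\;
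\While{$\max_k h_k>\frac32\theta$ and no two opposite directions are active}{
  compute $(\mu',h')$ by a push\;
  compute $(\mu'',h'')$ by Lemma~\ref{lem:round}\;
  $(\mu,h)\gets(\mu'',h'')$\;
}
\Return{$\mu$}
\caption{Drift Procedure}
\label{alg:drift}
\end{algorithm}

\begin{lemma}\label{lem:drift}
  Algorithm~\ref{alg:drift} (Drift Procedure) is correct and stops after
  at most $3nM\ln Q$ iterations. Each iteration makes $O(n^2)$ queries and
  takes time polynomial in $n$, $\log Q$ and the encoding length of $G$.
\end{lemma}

\begin{proof}
  By Lemmata~\ref{lem:push} and~\ref{lem:round}, $\mu$ stays short and
  local, $h$ stays a ledger for it, and an active direction stays active.
  So each coordinate has at most one direction that is ever pushed. Call
  an iteration \emph{full} if some $\alpha_k$ equals $1/n$.

  Consider an active direction $k$. Its rear value can only advance. While
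  the rear value stays the same, the rear mass is at least $1/Q$ and never
  increases, and it shrinks by a factor of at least $1-1/n$ whenever
  $\alpha_k=1/n$. For each rear value, there are thus at most $1+n\ln Q$
  iterations with $\alpha_k=1/n$. In total, at most $M(1+n\ln Q)$
  iterations are full.

  After an iteration that is not full, every direction $k$ that was active
  in it has $h_k\leq\theta+8n^2/Q\leq\frac32\theta$. Here we use
  Lemma~\ref{lem:push}~(ii), Lemma~\ref{lem:round}~(ii) and
  $\theta>\eta/(2n)$. So either the procedure stops, or a new direction
  has become active. As $1\leq|\Act|\leq n$ in every iteration, at most $n$
  iterations are not full. The number of iterations is therefore at most
  $n+M(1+n\ln Q)\leq3nM\ln Q$.

  Using $\ln Q\leq\sqrt Q$, it follows that at all times
  \[
    |h|\leq\rho+3nM\ln Q\cdot\frac{8n^2}{Q}
    \leq\rho+\frac{24n^3M}{\sqrt Q}\leq\rho+\frac{\eta}{2n}\leq\rho+\theta .
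  \]
  Recall that $\norm{r(\mu)}=\sum_i|h_i-h_{-i}|$. If the procedure stops
  with two opposite active directions, then
  $\norm{r(\mu)}\leq|h|-2\theta\leq\rho-\theta=(1-\frac1{2n})\rho$.
  Otherwise all $h_k$ are at most $\frac32\theta$, and
  $\norm{r(\mu)}\leq\frac32n\theta=\frac34\rho\leq(1-\frac1{2n})\rho$.

  An iteration evaluates $f$ on the supports of $\mu$, of at most $n$
  distributions $\mu_k$, and at one more point. These are $O(n^2)$ grid
  points. The lengths of the numbers do not accumulate. Indeed, after
  every iteration $\mu$ is short, each $h_{-i}$ is a multiple of $1/Q$ in
  $[0,2n]$, and $h_i=h_{-i}+r(\mu)_i$. So \eqref{eq:lp} always has
  polynomial size, and we can solve it in polynomial time~\cite{GLS}.
\end{proof}

\subsection{Refining the grid}

\begin{theorem}\label{thm:l1}
  Given oracle access to a nonexpansive map $f:[0,1]^n\to[0,1]^n$ and
  $\eps\in(0,1)$, a point $x$ with $\norm{f(x)-x}\leq\eps$ can be found
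  deterministically in time polynomial in $n$ and $\log(1/\eps)$. The
  algorithm makes $O(n^7\log^4(n/\eps))$ queries, at points with
  $O(\log(n/\eps))$ bits per coordinate.
\end{theorem}

\begin{proof}
  We may assume that $\eps$ is a power of two. Let $\gamma=\eps/(2n)$. The
  map $f_\gamma=(1-\gamma)f$ is a $(1-\gamma)$-contraction of $[0,1]^n$, and
  $\norm{f(x)-f_\gamma(x)}\leq\eps/2$ for all $x$. Let $y$ be its fixed
  point. Put $\eta=\gamma\eps/8$, $\Lambda=\ceil{\log_2(n/\eta)}$ and
  $\lambda=2^{-\Lambda}$. We start with the grid $\{0,1\}^n$ and proceed in
  rounds.

  In each round, we begin with the point mass at $0$, whose residual has
  norm at most $n$. We apply Algorithm~\ref{alg:drift} (Drift Procedure)
  to $f_\gamma$ repeatedly, until we have a local distribution $\mu$ with
  $\norm{r(\mu)}\leq\eta$. By Lemma~\ref{lem:drift}, this takes
  $O(n\Lambda)$ calls. Let $\prod_i[a_i,a_i']$ be a cell that supports
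  $\mu$, and let $\bar x$ be the mean of $\mu$. If
  $\norm{f(\bar x)-\bar x}\leq\eps$, we output $\bar x$. Otherwise, we add
  $(a_i+a_i')/2$ to $G_i$ for every $i$ with $a_i'-a_i>\lambda$.

  Suppose that the hypothesis of Lemma~\ref{lem:cellhit} holds in some
  round. Then $\norm{\bar x-y}\leq(\eta+n\lambda)/\gamma\leq\eps/4$, so
  \[
    \norm{f(\bar x)-\bar x}\leq\eps/2+\norm{f_\gamma(\bar x)-y}+\norm{y-\bar x}
    \leq\eps ,
  \]
  and we stop. Hence every other round halves, for some $i$, an interval of
  $G_i$ that is longer than $\lambda$ and has $y_i$ in its interior. For
  each $i$, this happens at most $\Lambda$ times. So there are at most
  $n\Lambda+1$ rounds, and all grids have size $M=O(n^2\Lambda)$.

  We have $\Lambda=O(\log(n/\eps))$ and $\log Q=O(\Lambda)$. All grid points
  have coordinates that are multiples of $\lambda$, and those of $\bar x$
  are multiples of $\lambda/Q$. In total, we make $O(n^2\Lambda^2)$ calls
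  with $O(n^3\Lambda^2)$ iterations each. The claims now follow from
  Lemma~\ref{lem:drift}.
\end{proof}

If $f$ is a $(1-\gamma)$-contraction with fixed point $y$, then
$\norm{x-y}\leq\norm{f(x)-x}/\gamma$ for all $x$. So we can also find a
point within distance $\eps$ of $y$, in time polynomial in $n$,
$\log(1/\eps)$ and $\log(1/\gamma)$.

\subsection{Least Tarski fixed points}
The subexponential algorithm of~\cite{GHH} searches for a fixed point of
a monotone map on an integer grid. For general monotone maps, this search
needs superpolynomially many queries~\cite{TarskiLB}. But the map
in~\cite{GHH} is also nonexpansive, since one more starting train causes
at most one more arrival. This property alone makes the search
efficient, even if we ask for the least fixed point.

\begin{theorem}\label{thm:tarski}
  Let $D:\{0,\ldots,N\}^n\to\{0,\ldots,N\}^n$ be monotone, and suppose that
  $\norm{D(w)-D(w')}\leq\norm{w-w'}$ for all $w,w'$. Given oracle access to
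  $D$, its least fixed point can be computed in time polynomial in $n$ and
  $\log N$.
\end{theorem}

\begin{proof}
  We extend $D$ to $[0,N]^n$ by
  \[
    f(x)=\int_0^1D\big(\floor{x_1+\xi},\ldots,\floor{x_n+\xi}\big)\,d\xi .
  \]
  The map $f$ is monotone, and we can evaluate it with at most $n+1$
  queries to $D$. It is nonexpansive, because
  $\int_0^1|\floor{a+\xi}-\floor{a'+\xi}|\,d\xi=|a-a'|$ for all reals
  $a,a'$.

  The rest is the discounting argument of Fan and Kim~\cite{FanKim}. With
  $J=nN$, the least fixed point of $D$ is the iterate $y=D^J(0)=f^J(0)$.
  Let $\gamma=1/(4J^2)$, and let $y_\gamma$ be the fixed point of
  $f_\gamma=(1-\gamma)f$. As $f$ is nonexpansive and
  $\norm{f(x)-f_\gamma(x)}\leq\gamma J$ for all $x$, induction gives
  $\norm{f_\gamma^J(0)-y}\leq\gamma J^2=1/4$. Monotonicity gives
  $f_\gamma^J(0)\leq y_\gamma$. It also gives $y_\gamma\leq y$, since
  $f_\gamma(y)\leq y$ and the iterates of $y$ converge to $y_\gamma$. Hence
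  $\norm{y_\gamma-y}\leq1/4$. After scaling the cube to $[0,1]^n$,
  Theorem~\ref{thm:l1} lets us find a point within distance $1/8$ of
  $y_\gamma$ in the original scale. Rounding it to the nearest integer
  point yields $y$.
\end{proof}

\end{document}
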